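\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lm}[thm]{LEMMA}
\theoremstyle{definition}
\newtheorem{defi}[thm]{DEFINITION}
\theoremstyle{remark}
\newtheorem{remark}[thm]{REMARK}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Smin}{S_{\min}}

\begin{document}

\title[Symmetry and entanglement of formation]{Symmetric states with non-additive entanglement of formation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the entanglement of formation of the unitarily invariant states of $N-1$ fermions and one further particle, and show that it is not additive. The entanglement cost of these states can be as small as $\frac34+o(1)$ times their entanglement of formation. The states are given in closed form, and the proofs are elementary.
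\end{abstract}

\maketitle

\centerline{Keywords: entanglement of formation, entanglement cost, additivity, fermions.}
\centerline{Subject Classification Numbers: 81P40, 81P42, 81P45}

\section{Introduction}

\subsection{Setting and notation}

All Hilbert spaces are finite dimensional and all logarithms are natural. We write $S$ for the von Neumann entropy, $H$ for the Shannon entropy, and $h(q)=-q\log q-(1-q)\log(1-q)$. The entanglement of a unit vector $\psi\in A\otimes B$ is $E(\psi)=S(\tr_A|\psi\rangle\langle\psi|)$. The {\em entanglement of formation} \cite{BDSW} of a density matrix $\rho$ on $A\otimes B$ is
\begin{equation}\label{EF}
E_F(\rho)=\min\Big\{\sum_k t_kE(\psi_k)\ :\ \rho=\sum_k t_k|\psi_k\rangle\langle\psi_k|\ ,\ t_k\geq 0\Big\}\ .
\end{equation}
When there are several copies of $A\otimes B$, entanglement always refers to the cut between all copies of $A$ and all copies of $B$. The {\em entanglement cost} $E_C(\rho)$ is the least rate at which pure entanglement must be consumed to produce many copies of $\rho$ by local operations and classical communication. Hayden, Horodecki and Terhal \cite{HHT} proved that
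\begin{equation}\label{EC}
E_C(\rho)=\lim_{m\to\infty}\frac1mE_F(\rho^{\otimes m})=\inf_{m}\frac1mE_F(\rho^{\otimes m})\ .
\end{equation}

Fix integers $3\leq N\leq d$. From now on,
$$A=\Lambda^{N-1}\C^d\qquad{\rm and}\qquad B=\C^d\ .$$
For $u\in\C^d$, let $c(u)$ be the fermionic annihilation operator, that is, the adjoint of $\varphi\mapsto u\wedge\varphi$. Put $c_j=c(e_j)$, where $\{e_1,\dots,e_d\}$ is the standard basis. Define
\begin{equation}\label{Jdef}
J:\Lambda^N\C^d\to A\otimes B\ ,\qquad J\varphi=\frac1{\sqrt N}\sum_{j=1}^d c_j\varphi\otimes e_j\ .
\end{equation}
Since $\sum_jc_j^*c_j$ counts particles, $J$ is an isometry. Since $c(u)$ is conjugate linear in $u$, any other orthonormal basis may be used in \eqref{Jdef}. By the anticommutation relations, the projection $P=JJ^*$ onto the totally antisymmetric vectors is
\begin{equation}\label{Pdef}
P=\frac1N\Big(\one-\sum_{i,j=1}^d c_j^*c_i\otimes|e_i\rangle\langle e_j|\Big)\ .
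\end{equation}
Its normalized trace is
\begin{equation}\label{tau}
\tau_d=\frac{\tr[P]}{\dim(A\otimes B)}=\frac1N\Big(1-\frac{N-1}{d}\Big)\ .
\end{equation}

\begin{defi} For $0\leq f\leq1$, $\rho_f$ is the density matrix on $A\otimes B$ given by
\begin{equation}\label{rhof}
\rho_f=f\,\frac{P}{\tr[P]}+(1-f)\,\frac{\one-P}{\tr[\one-P]}\ .
\end{equation}
We write $\rho_f^{(d)}$ when the value of $d$ has to be displayed.
\end{defi}

These are all of the states that are invariant under the natural action of $U(d)$. When $d=N$, $P$ projects onto a single maximally entangled vector, and the $\rho_f$ are the {\em isotropic states} on $\C^N\otimes\C^N$. The same definition with $N=2$ would give the {\em Werner states}.

Two functions of $f$ will be compared throughout. For $f,\tau\in[0,1]$ let
\begin{equation}\label{qdef}
q(f,\tau)=\big(\sqrt{f(1-\tau)}-\sqrt{\tau(1-f)}\big)^2=1-\big(\sqrt{f\tau}+\sqrt{(1-f)(1-\tau)}\big)^2\ ,
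\end{equation}
and put
$$f_*=\frac{4(N-1)}{N^2}\qquad{\rm and}\qquad \kappa=\frac{N\log(N-1)}{N-2}\ .$$
The first function is
\begin{equation}\label{Edef}
\cE(f)=\begin{cases}0& 0\leq f\leq 1/N\\
h(q)+q\log(N-1)\ ,\quad q=q(f,1/N)\ ,& 1/N\leq f\leq f_*\\
\log N-\kappa(1-f)& f_*\leq f\leq1\ ,\end{cases}
\end{equation}
and the second is
\begin{equation}\label{Rdef}
\cR_d(f)=h(q)+q\log(d^2-1)\ ,\qquad q=q(f,\tau_d)\ .
\end{equation}

\subsection{The problems considered}

It was long conjectured that $E_F$ is additive, so that $E_C=E_F$. Shor \cite{Shor} showed that this conjecture is equivalent to the additivity of the minimum output entropy of quantum channels, and to that of the Holevo information. It is also equivalent \cite{Pom,Shor} to {\em strong superadditivity}, the assertion that a state of two pairs has at least as much entanglement of formation as its two marginals together. Hastings \cite{Has} refuted all of these statements using random channels.

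Counterexamples without randomness took much longer to find. For R\'enyi entropies of order $p$, they were obtained by Grudka, Horodecki and Pankowski \cite{GHP} for $p>2$, using the antisymmetric subspace, and by Derksen and Lovitz \cite{DL} for all $p>1$. For the von Neumann entropy, Lovitz and Wu \cite{LW} and Zhen, Zhu, Chen and Wang \cite{ZZCW} gave deterministic algorithms that produce a counterexample, and Shou and Gorshkov \cite{SG} then gave a specific non-random one. The sizes of a number of known counterexamples are compared in \cite{Five}.

These are results about output entropies of channels. States for which $E_F$ is not additive can be extracted from them through the general equivalences, but this does not yield the value of $E_F$ on those states. Beyond two qubits, the main source of states on which \eqref{EF} can be evaluated is local symmetry, through the method of Terhal, Vollbrecht and Werner \cite{TV,VW}. Vollbrecht and Werner found that the relative entropy of entanglement already fails to be additive on Werner states \cite{VW}. Does $E_F$ fail to be additive on states of this kind, or do the closed formulas that symmetry provides also give the entanglement cost? For the isotropic states, Fang \cite{Fang} has recently proved that they do.

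We show that in general they do not, even when the invariant states form a single line segment, and that the discrepancy can be a fixed fraction of $E_F$. Our first result is that $E_F(\rho_f)$ does not depend on $d$.

\begin{thm}\label{Main1} For all $3\leq N\leq d$ and every state $\rho$ on $A\otimes B$, $E_F(\rho)\geq\cE(\tr[P\rho])$. For the invariant states there is equality:
$$E_F(\rho_f)=\cE(f)\ ,\qquad 0\leq f\leq 1\ .$$
\end{thm}

With two copies, the value of $d$ matters.

\begin{thm}\label{Main2} Let $N\geq500$ and $d\geq10N$. Then
$$E_F(\rho_f\otimes\rho_f)<2E_F(\rho_f)\qquad{\rm for\ all}\quad f_*<f<1\ .$$
For $f=\frac12$, the two sides differ by at least $1/(40N)$.
\end{thm}

This gap is small compared with $E_F(\rho_f)$. With many copies, and with $f$ closer to the separability threshold $1/N$, the relative gap is no longer small.

\begin{thm}\label{Main3} For all $3\leq N\leq d$ and $0<f<1$,
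\begin{equation}\label{costbd}
E_C(\rho_f)\leq\frac12\min_{N\leq d'\leq d}\cR_{d'}(f)\ .
\end{equation}
In particular, if $1<x<4$ is fixed, $N\to\infty$ and $d/N\to\infty$, then
\begin{equation}\label{ratio}
\limsup\frac{E_C(\rho_{x/N})}{E_F(\rho_{x/N})}\leq\frac34\ .
\end{equation}
\end{thm}

To our knowledge, these are the first states whose entanglement of formation, in the usual sense \eqref{EF}, is known in closed form and is shown to exceed their entanglement cost. Fermions serve here only to describe the space $A$, and no superselection rule is imposed. The effect is therefore different from the non-additivity found in \cite{SNSEL}, where the decompositions in \eqref{EF} are restricted to vectors of definite parity.

The fraction $\frac34$ can be read off from \eqref{Edef} and \eqref{Rdef}. A product vector has $\langle P\rangle\leq1/N$. To raise this to $x/N$, one must move a weight $q\approx(\sqrt x-1)^2/N$ out of the largest Schmidt coefficient. Because of the exclusion principle, the best one can do is to spread this weight over $N-1$ further coefficients, which costs about $q\log(N/q)\approx2q\log N$. Two pairs treated separately thus cost about $4q\log N$. With two pairs, however, one may start from a vector in which the two copies of $A$ are maximally entangled with each other, and so are the two copies of $B$. This is a product vector across the cut, and it gives $\langle P\rangle=\tau_d$ in each pair, which is nearly $1/N$ when $d\gg N$. A single perturbation of weight about $q$ now serves both pairs. It is spread over $d^2-1$ coefficients, and it costs about $q\log(d^2/q)\approx3q\log N$ as long as $\log d\approx\log N$.

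The use of a maximally entangled vector between a system and its conjugate is familiar from the work of Hayden and Winter \cite{HW} and Hastings \cite{Has}. The hard part of such arguments is usually the lower bound for one copy. Here that bound needs only the fact that fermionic occupation numbers are at most $1$, together with the known formula for isotropic states.

The same two computations give a short proof that the minimum output entropy $\Smin(\Phi)=\min_\rho S(\Phi(\rho))$ is not additive. As in Shor's channel extension \cite{Shor}, we trade the constraint on $\langle P\rangle$ for a measurement that is performed with small probability.

\begin{thm}\label{Main4} Let $N=1000$, $d=10^4$, $M=2^{5000}$ and $\varepsilon=\kappa/(\kappa+\log M)$. With $Q=\one-P$, define a channel with input space $A\otimes B$ and output space $B\oplus B\oplus(B\otimes\C^M)$ by
\begin{equation}\label{Phi}
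\Phi(X)=(1-\varepsilon)\tr_A[X]\ \oplus\ \varepsilon\tr_A[PXP]\ \oplus\ \Big(\varepsilon\tr_A[QXQ]\otimes\frac{\one}{M}\Big)\ .
\end{equation}
Then $\Smin(\Phi\otimes\Phi)\leq2\Smin(\Phi)-9\cdot10^{-5}$.
\end{thm}

We have not optimized the numerical constants. We do not know whether $\frac34$ is the true limit in \eqref{ratio}, and our results say nothing about additivity for Werner states.

\section{Background material}

It follows directly from \eqref{EF} that $E_F$ is convex, subadditive on tensor products, invariant under local isometries, and at most $\log\dim B$. In particular, $E_F$ does not increase when a state is averaged over local unitaries. We also use Nielsen's continuity theorem in the following form.

\begin{lm}[See \cite{Nie}]\label{cont} If $\omega_m$ and $\omega_m'$ are states on $(A\otimes B)^{\otimes m}$ such that $\|\omega_m-\omega'_m\|_1\to0$ as $m\to\infty$, then $|E_F(\omega_m)-E_F(\omega_m')|=o(m)$.
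\end{lm}

For $U\in U(d)$, let $\pi(U)=\Lambda^{N-1}U\otimes U$, which is a local unitary on $A\otimes B$.

\begin{defi}[Twirl] With ${\rm d}U$ denoting normalized Haar measure, the {\em twirl} of an operator $X$ on $A\otimes B$ is
$$\cT(X)=\int_{U(d)}\pi(U)X\pi(U)^*\,{\rm d}U\ .$$
\end{defi}

\begin{lm}\label{twirl} For all $X$, $\cT(X)=\tr[(\one-P)X]\,\rho_0+\tr[PX]\,\rho_1$.
\end{lm}

\begin{proof} By Pieri's rule \cite{FH}, $\pi$ is the sum of two inequivalent irreducible representations, with Young diagrams $(1^N)$ and $(2,1^{N-2})$. The first is the range of $J$, and hence of $P$. Now apply Schur's Lemma.
\end{proof}

\begin{lm}\label{mono} Let $N\leq d'\leq d$. Then for all $f$ and all $m\geq1$,
$$E_F\big((\rho_f^{(d)})^{\otimes m}\big)\leq E_F\big((\rho_f^{(d')})^{\otimes m}\big)\ .$$
Consequently $E_C(\rho_f^{(d)})\leq E_C(\rho_f^{(d')})$.
\end{lm}

\begin{proof} The inclusion $\C^{d'}\subset\C^d$ induces a local isometry from $\Lambda^{N-1}\C^{d'}\otimes\C^{d'}$ into $A\otimes B$. By \eqref{Pdef}, the compression of $P$ to this subspace is the corresponding projection in dimension $d'$. Lemma~\ref{twirl} then gives $\cT(\rho_f^{(d')})=\rho_f^{(d)}$, and $\cT^{\otimes m}$ is an average over local unitaries.
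\end{proof}

The next theorem is due to Terhal and Vollbrecht \cite{TV}, who expressed $E_F$ as a convex hull. The explicit form of this convex hull for every $N$ was confirmed by Fei and Li-Jost \cite{FL}.

\begin{thm}[See \cite{TV,FL}]\label{TVthm} For $d=N$, that is, for the isotropic states, $E_F(\rho_f)=\cE(f)$.
\end{thm}

It follows that $\cE$ is convex. Since it is non-negative and vanishes at $0$, it is non-decreasing. Convexity also shows that its affine piece is a lower bound everywhere:
\begin{equation}\label{line}
\cE(f)\geq L(f):=\log N-\kappa(1-f)\qquad{\rm for\ all}\quad 0\leq f\leq1\ .
\end{equation}

\begin{lm}\label{scalar} For every probability vector $p$ on $N$ points,
\begin{equation}\label{scalareq}
H(p)\geq\cE\Big(\frac1N\Big(\sum_j\sqrt{p_j}\Big)^2\Big)\ .
\end{equation}
\end{lm}

\begin{proof} Take $d=N$, so that $P$ projects onto $N^{-1/2}\sum_ja_j\otimes e_j$ for some orthonormal basis $\{a_j\}$ of $A$. The vector $\sum_j\sqrt{p_j}\,a_j\otimes e_j$ has entanglement $H(p)$, and its twirl is $\rho_f$ with $f=N^{-1}(\sum_j\sqrt{p_j})^2$. Now use Theorem~\ref{TVthm}.
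\end{proof}

\begin{remark} With $L$ in place of $\cE$, \eqref{scalareq} is the sharp logarithmic Sobolev inequality for the complete graph, due to Diaconis and Saloff-Coste \cite{DSC}. This weaker form suffices for Theorems~\ref{Main2} and \ref{Main4}.
\end{remark}

\section{The entanglement of formation of $\rho_f$}

A vector in $A\otimes B$ may have Schmidt rank as large as $d$. The next lemma shows that for the purpose of raising $\langle P\rangle$, nothing is gained by going beyond rank $N$.

\begin{lm}\label{onecopy} For every unit vector $\psi\in A\otimes B$, $E(\psi)\geq\cE(\langle\psi,P\psi\rangle)$.
\end{lm}

\begin{proof} Let $f=\langle\psi,P\psi\rangle$. Use the Schmidt decomposition to write $\psi=\sum_{j=1}^d\sqrt{p_j}\,a_j\otimes u_j$, where $\{u_j\}$ is an orthonormal basis of $\C^d$, the $a_j$ are unit vectors, and $E(\psi)=H(p)$. Choose a unit vector $\varphi\in\Lambda^N\C^d$ with $\langle J\varphi,\psi\rangle=\|J^*\psi\|=\sqrt f$, and let $n_j=\|c(u_j)\varphi\|^2$ be its occupation numbers. Using the basis $\{u_j\}$ in \eqref{Jdef},
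\begin{equation}\label{overlap}
\sqrt f=\frac1{\sqrt N}\sum_{j=1}^d\sqrt{p_j}\,\langle c(u_j)\varphi,a_j\rangle\leq\frac1{\sqrt N}\sum_{j=1}^d\sqrt{p_jn_j}\ .
\end{equation}

The occupation numbers satisfy $0\leq n_j\leq1$ and $\sum_jn_j=N$. The extreme points of the polytope defined by these conditions are the indicator functions of the $N$-element subsets $I$ of $\{1,\dots,d\}$. Indeed, a point with one non-integer coordinate has two, and these can be perturbed in opposite directions. Hence there is a family of such sets $I$, with weights $t_I>0$ summing to $1$, for which
$$n_j=\sum_{I\ni j}t_I\qquad{\rm for\ all}\ j\ .$$
For each $I$ in the family put $v_I=t_I\sum_{j\in I}p_j/n_j$. In the sums below we keep only those $I$ with $v_I>0$. For these, define a probability vector $p^I$ supported on $I$, and a number $f_I$, by
$$p^I_j=\frac{t_Ip_j}{v_In_j}\quad(j\in I)\qquad{\rm and}\qquad f_I=\frac1N\Big(\sum_{j\in I}\sqrt{p_j^I}\Big)^2\ .$$
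Then
$$p=\sum_Iv_Ip^I+\sum_{j\,:\,n_j=0}p_j\delta_j$$
exhibits $p$ as a convex combination of probability vectors. By the concavity of $H$, then Lemma~\ref{scalar}, and then the convexity of $\cE$ together with $\cE(0)=0$,
\begin{equation}\label{chain}
H(p)\geq\sum_Iv_IH(p^I)\geq\sum_Iv_I\cE(f_I)\geq\cE\Big(\sum_Iv_If_I\Big)\ .
\end{equation}
On the other hand, by the Cauchy--Schwarz inequality and \eqref{overlap},
$$\Big(\sum_Iv_If_I\Big)^{1/2}\geq\sum_I\sqrt{t_Iv_If_I}=\frac1{\sqrt N}\sum_It_I\sum_{j\in I}\sqrt{\frac{p_j}{n_j}}=\frac1{\sqrt N}\sum_{j=1}^d\sqrt{p_jn_j}\geq\sqrt f\ .$$
(The omitted sets $I$ contribute nothing to the double sum, because $p$ vanishes on them.) Since $\cE$ is non-decreasing, \eqref{chain} yields $H(p)\geq\cE(f)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main1}] Apply Lemma~\ref{onecopy} to each vector in an optimal decomposition of $\rho$, and use the convexity of $\cE$. This gives $E_F(\rho)\geq\cE(\tr[P\rho])$. The reverse inequality for $\rho_f$ follows from Theorem~\ref{TVthm} and Lemma~\ref{mono} with $d'=N$.
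\end{proof}

\section{The canonical purification of $\rho_f$}

Let $\{b_\mu\}$ be the orthonormal basis of $A\otimes B$ consisting of the vectors $(e_{i_1}\wedge\dots\wedge e_{i_{N-1}})\otimes e_j$ with $i_1<\dots<i_{N-1}$. To an operator $X$ on $A\otimes B$ we associate the vector
$$|X\rangle=\sum_\mu Xb_\mu\otimes b_\mu\ \in\ (A_1\otimes B_1)\otimes(A_2\otimes B_2)\ ,$$
so that $\langle X|Y\rangle=\tr[X^*Y]$. A product operator $Y\otimes Z$ corresponds to the product of $|Y\rangle\in A_1\otimes A_2$ and $|Z\rangle\in B_1\otimes B_2$, these vectors being defined in the same way.

\begin{defi} The {\em canonical purification} of $\rho_f$ is the unit vector $\psi_f=|\rho_f^{1/2}\rangle$.
\end{defi}

Since $\rho_0$ and $\rho_1$ have orthogonal supports, $\psi_0$ and $\psi_1$ are orthonormal, and
\begin{equation}\label{psif}
\psi_f=\sqrt{1-f}\,\psi_0+\sqrt f\,\psi_1\ .
\end{equation}
By \eqref{Pdef}, $P$ is real and symmetric in the basis $\{b_\mu\}$. Therefore the marginals of $\psi_f$ on $A_1\otimes B_1$ and on $A_2\otimes B_2$ are both equal to $\rho_f$. Moreover, if $P_i$ denotes $P$ acting on the $i$th pair, then $P_1|X\rangle=|PX\rangle$ and $P_2|X\rangle=|XP\rangle$, whence
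\begin{equation}\label{corr}
P_1\psi_k=P_2\psi_k=k\,\psi_k\ ,\qquad k=0,1\ .
\end{equation}
The quantity $E(\psi_f)$ is known as the {\em reflected entropy} of $\rho_f$ \cite{DF}.

\begin{lm}\label{refl} For all $0\leq f\leq1$, $E(\psi_f)=\cR_d(f)$.
\end{lm}

\begin{proof} For a $d\times d$ matrix $T$, let $\Gamma(T)=\sum_{i,j}T_{j,i}c_j^*c_i$, acting on $A$. Suppose that $T$ is self-adjoint and traceless, with eigenvalues $\lambda_1,\dots,\lambda_d$. The eigenvalues of $\Gamma(T)$ are the sums $\sum_{j\in I}\lambda_j$ with $|I|=N-1$. Thus $\tr[\Gamma(T)]=0$, and since $\sum_{i\neq j}\lambda_i\lambda_j=-\tr[T^2]$,
\begin{equation}\label{gam}
\tr[\Gamma(T)^2]=\left(\binom{d-1}{N-2}-\binom{d-2}{N-3}\right)\tr[T^2]=\binom{d-2}{N-2}\tr[T^2]\ .
\end{equation}

Let $T_0=d^{-1/2}\one$, and complete this to a Hilbert--Schmidt orthonormal basis $T_0,\dots,T_{d^2-1}$ consisting of self-adjoint matrices. Then $\sum_\alpha T_\alpha\otimes T_\alpha=\sum_{i,j}|e_j\rangle\langle e_i|\otimes|e_i\rangle\langle e_j|$, and \eqref{Pdef} becomes
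$$P=\tau_d\one-\frac1N\sum_{\alpha=1}^{d^2-1}\Gamma(T_\alpha)\otimes T_\alpha\ .$$
As $\rho_f^{1/2}$ is a real linear combination of $\one$ and $P$, there are real numbers $a$ and $b$ such that
\begin{equation}\label{schmidt}
\psi_f=a\,|\one\rangle\otimes|\one\rangle+b\sum_{\alpha=1}^{d^2-1}|\Gamma(T_\alpha)\rangle\otimes|T_\alpha\rangle\ .
\end{equation}
By \eqref{gam} and polarization, the vectors $|\Gamma(T_\alpha)\rangle$, $\alpha\geq1$, are mutually orthogonal and of equal length. They are also orthogonal to $|\one\rangle$. Hence \eqref{schmidt} is a Schmidt decomposition, up to normalization and signs, and its last $d^2-1$ coefficients are equal. The square of the first coefficient is
$$\frac{\big(\tr[\rho_f^{1/2}]\big)^2}{\dim(A\otimes B)}=\big(\sqrt{f\tau_d}+\sqrt{(1-f)(1-\tau_d)}\big)^2=1-q(f,\tau_d)\ ,$$
and \eqref{Rdef} follows.
\end{proof}

Since $h(q)\leq q\log(e/q)$, and since $q\mapsto q\log(ed^2/q)$ is increasing on $(0,1]$, we have
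\begin{equation}\label{Rbound}
\cR_d(f)\leq\bar q\,\log\frac{ed^2}{\bar q}\qquad{\rm whenever}\quad q(f,\tau_d)\leq\bar q\leq1\ .
\end{equation}

\subsection{The vector $\psi_{f_*}$ violates strong superadditivity}

By Theorem~\ref{Main1} and Lemma~\ref{refl}, strong superadditivity would require $\cR_d(f)\geq2\cE(f)$.

\begin{lm}\label{gap} Let $N\geq500$ and $d=10N$, and put $\Delta=2\cE(f_*)-\cR_d(f_*)$. Then
$$N\Delta\geq0.682\log N-4.1>0.1\ .$$
\end{lm}

\begin{proof} We have $1-f_*=(1-2/N)^2$. Hence by \eqref{Edef},
$$N\cE(f_*)=N\log N-(N-2)\log(N-1)=2\log N+(N-2)\log\frac N{N-1}\geq2\log N+1-\frac2N\ ,$$
and therefore
\begin{equation}\label{lower}
2N\cE(f_*)\geq4\log N+1.99\ .
\end{equation}

Write $\tau_d=s^2/N$, so that $\sqrt{0.9}<s<1$ by \eqref{tau}, and let $q=q(f_*,\tau_d)$. Since $f_*>\tau_d$, \eqref{qdef} and the arithmetic-geometric mean inequality give
\begin{align*}
\sqrt{Nq}&=2\sqrt{\Big(1-\frac1N\Big)\Big(1-\frac{s^2}N\Big)}-s\Big(1-\frac2N\Big)\\
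&\leq2-\frac{1+s^2}N-s+\frac{2s}N\ \leq\ 2-s\ .
\end{align*}
Thus $Nq\leq(2-\sqrt{0.9})^2<1.106$, and by \eqref{Rbound},
\begin{equation}\label{upper}
N\cR_d(f_*)\leq1.106\Big(3\log N+1+\log\frac{100}{1.106}\Big)\leq3.318\log N+6.09\ .
\end{equation}
Subtract \eqref{upper} from \eqref{lower}, and note that $\log500>6.2$.
\end{proof}

\section{From correlated pairs to two independent pairs}

The two pairs in $\psi_{f_*}$ are correlated, so Lemma~\ref{gap} is not yet a statement about a tensor product. Strong superadditivity and additivity are equivalent as universal statements \cite{Pom,Shor}. In our family the passage from one to the other can be made explicitly, because $\cE$ is affine on $[f_*,1]$.

\begin{proof}[Proof of Theorem~\ref{Main2}] By Theorem~\ref{Main1} and Lemma~\ref{mono}, we may take $d=10N$. Write $\rho_*=\rho_{f_*}$, and let $\sigma$ be the result of applying $\cT\otimes\cT$ to $|\psi_{f_*}\rangle\langle\psi_{f_*}|$. By Lemma~\ref{refl} and the definition of $\Delta$,
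\begin{equation}\label{sig}
E_F(\sigma)\leq\cR_d(f_*)=2L(f_*)-\Delta\ .
\end{equation}
By Lemma~\ref{twirl} and \eqref{corr},
$$\sigma=(1-f_*)\,\rho_0\otimes\rho_0+f_*\,\rho_1\otimes\rho_1=\rho_*\otimes\rho_*+\lambda\,(\rho_1-\rho_*)\otimes(\rho_1-\rho_*)\ ,\qquad\lambda=\frac{f_*}{1-f_*}\ .$$

For $f_*<f<1$ we have $\rho_f=(1-t)\rho_*+t\rho_1$ with $t=(f-f_*)/(1-f_*)$. Hence for every real $u$,
\begin{multline}\label{mix}
\rho_f\otimes\rho_f=u\sigma+\big((1-t)^2-u(1+\lambda)\big)\rho_*\otimes\rho_*+(t^2-u\lambda)\,\rho_1\otimes\rho_1\\
+\big(t(1-t)+u\lambda\big)(\rho_*\otimes\rho_1+\rho_1\otimes\rho_*)\ .
\end{multline}
This is a convex combination of five states if we choose
$$u=\min\Big\{\frac{(1-t)^2}{1+\lambda},\frac{t^2}{\lambda}\Big\}=\frac1{1-f_*}\min\Big\{(1-f)^2,\frac{(f-f_*)^2}{f_*}\Big\}>0\ .$$

Consider the affine functional $\ell(\omega)=L(\tr[P_1\omega])+L(\tr[P_2\omega])$ on states of two pairs. Each of the four product states on the right in \eqref{mix} satisfies $E_F(\omega)\leq\ell(\omega)$, by subadditivity and Theorem~\ref{Main1}, while $E_F(\sigma)\leq\ell(\sigma)-\Delta$ by \eqref{sig}. The convexity of $E_F$ now gives
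$$E_F(\rho_f\otimes\rho_f)\leq\ell(\rho_f\otimes\rho_f)-u\Delta=2E_F(\rho_f)-u\Delta\ .$$
By Lemma~\ref{gap}, $\Delta>1/(10N)$. For $f=\frac12$ we have $u\geq\frac14$, since $f_*<0.01$.
\end{proof}

\section{The entanglement cost of $\rho_f$}

In \eqref{mix} the correlated state carries only the weight $u$, which tends to zero with $f-f_*$. With many pairs we can do much better. A state of $m$ pairs that is invariant under permutations, and under the twirl of each pair, is determined by the distribution of the single observable $\sum_iP_i$. It is therefore enough to make this distribution nearly binomial. A tensor power of $\psi_f$ gives the right mean, but twice the right variance. We replace it by a vector in which $\sum_iP_i$ is confined to a window of bounded length, at almost no expense in entanglement.

\begin{lm}\label{cost} For $0<f<1$, $E_C(\rho_f)\leq\frac12E(\psi_f)$.
\end{lm}

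\begin{proof} Let $m=2n+1$. For $0\leq k\leq m$, let $\Omega_k$ be the average of $\rho_{y_1}\otimes\dots\otimes\rho_{y_m}$ over all $y\in\{0,1\}^m$ with exactly $k$ ones. Then
$$\rho_f^{\otimes m}=\sum_{k=0}^m\beta_k\Omega_k\ ,\qquad\beta_k=\binom mkf^k(1-f)^{m-k}\ .$$
Let $\cS$ be $\cT^{\otimes m}$ followed by the average over all permutations of the $m$ pairs. This is an average over local unitaries. By Lemma~\ref{twirl},
\begin{equation}\label{symm}
\cS(\omega)=\sum_{k=0}^m\tr[\Pi_k\omega]\,\Omega_k\ ,
\end{equation}
where $\Pi_k$ is the spectral projection of $\sum_iP_i$ for the eigenvalue $k$.

Group the first $2n$ pairs into $n$ blocks of two. For $0\leq j\leq n$, define
$$D_{n,j}=\binom nj^{-1/2}\sum_{y\in\{0,1\}^n\,:\,y_1+\dots+y_n=j}\psi_{y_1}\otimes\dots\otimes\psi_{y_n}\ .$$
These vectors are orthonormal, and by \eqref{corr}, $D_{n,j}$ is an eigenvector of $\sum_{i\leq2n}P_i$ with eigenvalue $2j$. Fix an integer $w\geq2$, and let $G_n$ be the set of multiples $a$ of $w$ such that $|a-fn|\leq n^{2/3}$. For large $n$, each $a\in G_n$ satisfies $0<a<n-w$, and we put
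$$\Psi_a=\frac1{\sqrt w}\sum_{j=a}^{a+w-1}D_{n,j}\qquad{\rm and}\qquad\Theta_a=\frac1{2w}\sum_{k=2a}^{2a+2w-1}\Omega_k\ .$$
By \eqref{symm}, $\Theta_a=\cS(|\Psi_a\rangle\langle\Psi_a|\otimes\rho_{1/2})$, the last pair supplying the odd values of $k$. Therefore
\begin{equation}\label{theta}
E_F(\Theta_a)\leq E(\Psi_a)+\log d\ .
\end{equation}

We next estimate $E(\Psi_a)$. The marginal $\gamma$ of $\Psi_a$ on one block is the same for all blocks, and is supported on the span of $\psi_0$ and $\psi_1$. From
$$D_{n,j}=\sqrt{1-\frac jn}\ \psi_0\otimes D_{n-1,j}+\sqrt{\frac jn}\ \psi_1\otimes D_{n-1,j-1}$$
we find that its entries in this basis are
$$\gamma_{1,1}=1-\gamma_{0,0}=\frac1w\sum_{j=a}^{a+w-1}\frac jn\qquad{\rm and}\qquad\gamma_{0,1}=\gamma_{1,0}=\frac1w\sum_{j=a}^{a+w-2}\sqrt{\Big(1-\frac jn\Big)\frac{j+1}n}\ .$$
As $n\to\infty$, $\gamma$ converges, uniformly in $a\in G_n$, to
$$\gamma^{(w)}=\left[\begin{array}{cc}1-f&(1-\frac1w)\sqrt{f(1-f)}\\(1-\frac1w)\sqrt{f(1-f)}&f\end{array}\right]\ .$$
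Let $s_w=S(\tr_{A_1A_2}[\gamma^{(w)}])$. By the subadditivity and the continuity of the entropy,
\begin{equation}\label{psia}
E(\Psi_a)\leq nS(\tr_{A_1A_2}[\gamma])=ns_w+o(n)\ ,
\end{equation}
uniformly in $a\in G_n$.

It remains to approximate $\rho_f^{\otimes m}$ by a mixture of the $\Theta_a$. Let $r_a=\sum_{k=2a}^{2a+2w-1}\beta_k$ and $r=\sum_{a\in G_n}r_a$. The windows $[2a,2a+2w)$ are disjoint, and for large $n$ they cover all $k$ with $|k-fm|\leq n^{2/3}$. Hence $r\to1$ by Chebyshev's inequality. Within each window, $|\beta_k-r_a/(2w)|$ is at most the total variation of $\beta$ over that window. Since $\beta$ is unimodal, its total variation over $\{0,\dots,m\}$ is at most $2\max_k\beta_k$. Thus
$$\Big\|\rho_f^{\otimes m}-\sum_{a\in G_n}\frac{r_a}{r}\Theta_a\Big\|_1\leq2(1-r)+4w\max_k\beta_k\ \longrightarrow\ 0\ .$$
Lemma~\ref{cont}, the convexity of $E_F$, \eqref{theta} and \eqref{psia} now give $E_F(\rho_f^{\otimes m})\leq ns_w+o(n)$. By \eqref{EC}, $E_C(\rho_f)\leq s_w/2$. Finally, as $w\to\infty$, $\gamma^{(w)}\to|\psi_f\rangle\langle\psi_f|$ by \eqref{psif}, and so $s_w\to E(\psi_f)$.
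\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main3}] The bound \eqref{costbd} follows from Lemma~\ref{mono}, together with Lemmas~\ref{cost} and \ref{refl} applied in dimension $d'$.

Now let $f=x/N$ with $1<x<4$, so that $1/N<f<f_*$ for large $N$. By \eqref{qdef}, $Nq(f,1/N)\to(\sqrt x-1)^2$. Since $h(q)=q\log(1/q)+O(q)$, Theorem~\ref{Main1} gives
$$E_F(\rho_{x/N})=(2+o(1))\,(\sqrt x-1)^2\,\frac{\log N}N\ .$$
Take $d'=\min\{d,\lfloor N\log N\rfloor\}$. Then $d'/N\to\infty$ and $\log d'/\log N\to1$. By \eqref{tau}, $N\tau_{d'}\to1$, and hence $Nq(f,\tau_{d'})\to(\sqrt x-1)^2$ as well. Therefore
$$\cR_{d'}(x/N)=(3+o(1))\,(\sqrt x-1)^2\,\frac{\log N}N\ ,$$
and \eqref{ratio} follows from \eqref{costbd}.
\end{proof}

\begin{remark} For $d=N$ we have $\tau_d=1/N^2$, which is far below the value $1/N$ that product vectors can reach. Then $\cR_N(x/N)=(3x+o(1))N^{-1}\log N$, and for $1<x<4$ this exceeds $2\cE(x/N)$ when $N$ is large. This agrees with Fang's theorem \cite{Fang}. Thus the isotropic state and $\rho_f^{(d)}$ have the same entanglement of formation, while in the regime of \eqref{ratio} the second is strictly cheaper to produce.
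\end{remark}

\section{A channel for $N=1000$, $d=10^4$}

The channel \eqref{Phi} always outputs $B$. With probability $\varepsilon$ it first measures $P$, and if the outcome is $0$ it appends noise of entropy $\log M$. The direct sum records which of the three events occurred. The value of $\varepsilon$ has been chosen so that
\begin{equation}\label{balance}
\varepsilon\log M=(1-\varepsilon)\kappa\ ,
\end{equation}
which makes the noise cancel the slope of the line $L$.

\begin{proof}[Proof of Theorem~\ref{Main4}] By concavity, $\Smin(\Phi)$ is attained at a pure input $\psi$. Let $f=\langle\psi,P\psi\rangle$. The three blocks of the output have traces $1-\varepsilon$, $\varepsilon f$ and $\varepsilon(1-f)$. Expanding the entropy of the direct sum and dropping non-negative terms,
$$S(\Phi(|\psi\rangle\langle\psi|))\geq h(\varepsilon)+(1-\varepsilon)E(\psi)+\varepsilon(1-f)\log M\ .$$
By Lemma~\ref{onecopy} and \eqref{line}, $E(\psi)\geq\log N-\kappa(1-f)$. With \eqref{balance}, this yields
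\begin{equation}\label{one}
\Smin(\Phi)\geq h(\varepsilon)+(1-\varepsilon)\log N\ .
\end{equation}

Now apply $\Phi\otimes\Phi$ to $\psi_{f_*}$. The record of which copies are measured has entropy $2h(\varepsilon)$. If neither is measured, the state of $B_1\otimes B_2$ has entropy $\cR_d(f_*)$. If at least one is measured, then by \eqref{psif} and \eqref{corr} there is a single common outcome $k$, equal to $1$ with probability $f_*$, and the input collapses to $\psi_k$. The state of $B_1\otimes B_2$ then has entropy $\cR_d(k)$, and if $k=0$ each measured copy adds $\log M$. The output entropy is therefore
\begin{equation}\label{two}
2h(\varepsilon)+(1-\varepsilon)^2\cR_d(f_*)+(2\varepsilon-\varepsilon^2)Z+2\varepsilon(1-f_*)\log M\ ,
\end{equation}
where
$$Z=h(f_*)+f_*\cR_d(1)+(1-f_*)\cR_d(0)\ .$$
By \eqref{balance}, the last term in \eqref{two} equals $2(1-\varepsilon)(\log N-\cE(f_*))$. Comparing \eqref{two} with \eqref{one},
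\begin{equation}\label{final}
2\Smin(\Phi)-\Smin(\Phi\otimes\Phi)\geq(1-\varepsilon)\Delta-2\varepsilon Z=(1-\varepsilon)\Big(\Delta-\frac{2\kappa Z}{\log M}\Big)\ .
\end{equation}

We have $f_*\leq4/N$ and $\cR_d(1)\leq2\log d$. Also $q(0,\tau_d)=\tau_d\leq1/N$, so that \eqref{Rbound} applies to $\cR_d(0)$ with $\bar q=1/N$. For $N=1000$ and $d=10^4$, this gives
$$NZ\leq4\log\frac{eN}4+8\log d+\log(eNd^2)<26.1+73.7+26.4<127\ .$$
Moreover, $N\Delta>0.6$ by Lemma~\ref{gap}. Finally, $\kappa<6.93$ and $\log M>3465$, so that $\varepsilon<\kappa/\log M<0.002$. The right side of \eqref{final} is thus larger than $0.998\,(0.6-0.508)/1000>9\cdot10^{-5}$.
\end{proof}

\section{Appendix}

For completeness, we recall the standard passage from minimum output entropy to Holevo information; see \cite{Shor}. The Holevo information of a channel $\Phi$ is
$$\chi(\Phi)=\max\Big\{S\Big(\sum_kt_k\Phi(\omega_k)\Big)-\sum_kt_kS(\Phi(\omega_k))\Big\}\ ,$$
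the maximum being over finite ensembles of input states. Let $K$ be the output dimension of $\Phi$, and let $W_1,\dots,W_{K^2}$ be the Weyl unitaries on the output space, so that $K^{-2}\sum_zW_zYW_z^*=\tr[Y]\one/K$ for all $Y$. Adjoin an input register $\C^{K^2}$ and define
$$\widetilde\Phi(X)=\sum_zW_z\,\Phi(\langle z|X|z\rangle)\,W_z^*\ .$$

\begin{lm} For all $m\geq1$, $\chi(\widetilde\Phi^{\otimes m})=m\log K-\Smin(\Phi^{\otimes m})$.
\end{lm}

\begin{proof} Every output of $\widetilde\Phi^{\otimes m}$ is a mixture of unitary conjugates of outputs of $\Phi^{\otimes m}$. Its entropy therefore lies between $\Smin(\Phi^{\otimes m})$ and $m\log K$, which gives the upper bound. The bound is attained by sending a minimizer for $\Phi^{\otimes m}$ together with uniformly distributed labels $z_1,\dots,z_m$.
\end{proof}

For the channel of Theorem~\ref{Main4}, it follows that $\chi(\widetilde\Phi\otimes\widetilde\Phi)\geq2\chi(\widetilde\Phi)+9\cdot10^{-5}$.

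\end{document}
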